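\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SMod}{SMod}
\DeclareMathOperator{\LMod}{LMod}
\DeclareMathOperator{\Deck}{Deck}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\p}[1]{\medskip\noindent{\bf #1.}}

\title{The Birman--Hilden Property is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A branched cover of surfaces has the Birman--Hilden property if the lifting of mapping classes is injective, modulo deck transformations. We prove that no algorithm can tell whether a given finite cover has this property. This holds already for covers of the sphere with four branch points that are fully ramified over three of them and that satisfy Winarski's necessary condition, the weak curve lifting property. In particular, that condition is not sufficient. The proof encodes the word problem of an arbitrary finitely presented group in the motion of finitely many points on a surface.
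\end{abstract}
\maketitle

\section{Introduction}
Lifting homeomorphisms through a branched cover is one of the few known ways to map one mapping class group to another. The first thing to ask about such a map is whether it is injective. For regular covers it always is. The purpose of this paper is to show that for irregular covers the question has no algorithmic answer.

Let $p:\widetilde X\to X$ be a connected finite branched cover of closed oriented surfaces, with $\chi(\widetilde X)<0$. The branch points are marked in $X$, and no points are marked in $\widetilde X$. Write $\LMod(X)$ for the finite-index subgroup of $\Mod(X)$ formed by the classes that lift, and $\SMod(\widetilde X)\le\Mod(\widetilde X)$ for the group of their lifts. The cover has the {\it Birman--Hilden property} if the lifting homomorphism
\[
\Phi:\LMod(X)\to\SMod(\widetilde X)/\Deck(p)
\]
is injective. The cover is {\it fully ramified} over a branch point if every preimage of that point is ramified.

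Winarski \cite{W} asked which covers have the Birman--Hilden property; see \cite{MW} for a survey. The principal known results are these:
\begin{itemize}
\item {\it Regular covers} have the property, by Birman--Hilden \cite{BH} and Maclachlan--Harvey \cite{MH}.
\item {\it Unbranched covers} have it, by Aramayona--Leininger--Souto \cite{ALS}.
\item {\it Covers that are fully ramified over every branch point} have it, by Winarski \cite{W}. For surfaces of infinite type see \cite{CHJMQ}.
\item {\it A necessary condition} is the {\it weak curve lifting property}: the preimage of each essential simple closed curve has an essential component. Winarski proved this, gave an algorithm that checks the condition, and used it to rule out most simple covers \cite{W}.
\end{itemize}
One might hope to close the gap with a finite test of the same kind. We show that there is none.

\p{The word problem} A cover is specified by finitely many permutations, its monodromy. Our main result is the following.

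\begin{theorem}\label{main}
There is an algorithm that takes a finite presentation of a group $G$ and a word $\omega$ in the generators, and returns a finite cover $p:\widetilde X\to X$ such that:
\begin{enumerate}
\item $X$ is a sphere with four branch points, $p$ is fully ramified over three of them, and $\chi(\widetilde X)<0$;
\item $p$ has the weak curve lifting property;
\item $p$ has the Birman--Hilden property if and only if $\omega\neq1$ in $G$.
\end{enumerate}
\end{theorem}

We construct the cover in Section \ref{construction} and finish the proof in Section \ref{proof}.

The halting problem reduces to the word problem of a finitely presented group, by the theorem of Novikov and Boone \cite[Chapter 12]{Rotman}. In the other direction, a failure of the Birman--Hilden property can be found by search, since mapping class groups have solvable word problem. So we obtain the exact complexity.

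\begin{corollary}\label{undecidable}
No algorithm decides whether a finite branched cover has the Birman--Hilden property. The set of covers with the property is $\Pi^0_1$-complete, and it remains so among the covers that satisfy {\rm(1)} and {\rm(2)}.
\end{corollary}

It follows that the word length of the shortest nontrivial element of $\ker\Phi$ is not bounded by any computable function of the degree of $p$. Also, if ZFC is consistent, then some cover has the Birman--Hilden property although ZFC cannot prove this.

\p{Weak curve lifting} Taking $\omega$ to be trivial, we see that Winarski's necessary condition has no converse.

\begin{corollary}
There are covers that have the weak curve lifting property and do not have the Birman--Hilden property.
\end{corollary}

\p{Sharpness} Neither number in part (1) can be improved. If $X$ is a sphere with three branch points, then $\Mod(X)$ is finite and $\ker\Phi$ is trivial (see the proof of Proposition \ref{dictionary}). If $p$ is fully ramified over all four points, then Winarski's theorem applies. We do not determine for which other fixed bases the problem is undecidable.

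\p{Related problems} Our source of undecidability is Mihailova's subgroup of a product of two free groups \cite{Mih}. Unsolvable problems about subgroups of mapping class groups were found by Bridson \cite{Bridson} and by Kazachkov \cite{Kaz}. Closest to our result, Yang and Zhang \cite{YZ} proved that one cannot decide whether given elements of a right-angled Artin group, or two given integer matrices, generate freely. In those results the subgroup may be chosen at will. Here we may choose only the cover, and we must then control $\Phi$ on a whole finite-index subgroup of $\Mod(X)$. Most of our work goes into this, and we do not use \cite{Bridson,Kaz,YZ}.

\p{Outline} Moving one branch point of $X$ moves a finite set of particles on a cover. We arrange that two of the particles can collide at a moment when nothing else collides, and we join these two by a rubber band. Then $\Phi$ is injective unless some motion stretches the band and brings it back. A particle that catches the band is normally unable to let go. We use one family of particles to confine the motion to a finite tree, and a second family to force it to follow the rules of a finite automaton. The two ends of the band record the two coordinates of an element of Mihailova's subgroup.

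\section{Branched Covers and Moving Points}
In this section we restate the Birman--Hilden property in terms of braids, and the word problem in terms of an automaton.

\subsection{Systems of particles}
From now on $X=\mathbb C\cup\{\infty\}$, with marked points $0,1,\infty$ and $x_0=1/2$. The group $F=\pi_1(X\setminus\{0,1,\infty\},x_0)$ is free on counterclockwise loops $\tau_0,\tau_1$ about $0$ and $1$. Pushing $x_0$ identifies $F$ with a finite-index subgroup of $\Mod(X)$.

Let $Y\to X$ be a connected finite cover branched only over $0,1,\infty$. The preimage of $[0,1]$ is a graph with {\it black} vertices over $0$ and {\it white} vertices over $1$. Each complementary face contains one preimage of $\infty$, its {\it center}. Every finite connected bipartite graph with a cyclic order at each vertex arises in this way. We identify each edge with its midpoint, a preimage of $x_0$.

Number the edges at a vertex counterclockwise, modulo the valence. We say that edge $i+k$ is $k$ {\it notches} from edge $i$, and that a path entering along $i$ and leaving along $i+k$ {\it turns by} $k$. For $k\ne0$, the loop $\tau_0^k$ is a {\it black step} with {\it turn} $k$, and $\tau_1^k$ is a {\it white step}. Under a black step every edge visits its black vertex and moves $k$ notches around it.

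A {\it system} consists of such a cover $Y$, a set of {\it marked} vertices, and a nonempty set of edges called {\it particles}. Let $Y^\circ$ be $Y$ with the marked vertices and the face centers removed. Let $F_Y\le F$ be the finite-index normal subgroup of loops all of whose lifts to $Y$ are closed. Lifting a loop at all of the particles at once gives a homomorphism $\Psi$ from $F_Y$ to a pure braid group of $Y^\circ$.

\begin{proposition}\label{dictionary}
Suppose that $Y$ has positive genus and no vertex of valence one. Let $E\subset Y$ consist of the particles, the marked vertices and the face centers, and let $\widetilde X\to Y$ be a cyclic $3$-fold cover with branch locus $E$. Then the composition $p:\widetilde X\to X$ satisfies part {\rm(1)} of Theorem \ref{main}. It has the Birman--Hilden property if and only if $\Psi$ is injective.
\end{proposition}
\begin{proof}
The $3$-fold cover exists because $|E|\ge2$. The first assertion is clear, with full ramification over $0,1,\infty$.

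For any cover with $\chi(\widetilde X)<0$, the kernel of $\Phi$ is torsion free. Indeed, as in \cite{W}, a torsion element is represented by a periodic homeomorphism. One of its lifts is periodic and isotopic to the identity, and so is the identity.

The braid group of $Y^\circ$ embeds in the mapping class group of $(Y,E)$, because $\chi(Y^\circ)<0$. For $\gamma\in F_Y$, the push along $\gamma$ lifts to a homeomorphism of $Y$ representing $\Psi(\gamma)$. For $\gamma$ in a finite-index subgroup of $F_Y$ this lifts further to $\widetilde X$. The regular cover $\widetilde X\to Y$ has the Birman--Hilden property \cite{BH,MH}, and all deck groups are finite. So for such $\gamma$, the element $\Phi(\gamma)$ has finite order if and only if $\Psi(\gamma)$ does. Since both kernels are torsion free, one is trivial exactly when the other is.
\end{proof}

\subsection{An automaton}\label{automaton}
Let $P=\langle\alpha,\beta\mid\alpha^3,\beta^3\rangle$, and write $\alpha_1,\beta_1,\alpha_2,\beta_2$ for the generators of $P\times P$. Embed the free group on the generators of $G$ in $P$. Let $M\le P\times P$ be generated by the pairs $(a,a)$, for $a$ a generator of $G$, and $(r,1)$, for $r$ a relator. Mihailova's lemma \cite{Mih} says that $(\omega,1)\in M$ if and only if $\omega=1$ in $G$.

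Form a directed graph $\Delta$ with edges labeled by $\alpha_1,\beta_1,\alpha_2,\beta_2$ as follows. At a base vertex attach one loop spelling each generator of $M$. Also attach a path spelling $(\omega,1)^{-1}$, ending at a new vertex $q_\omega$. Edges may be read backwards. Then $\omega=1$ if and only if some path from the base vertex to $q_\omega$ has trivial label in $P\times P$.

Let $Q$ be the $\mathbb F_3$-vector space whose basis consists of the edges of $\Delta$, the vertices other than the base vertex, and one more vector $d$. Regard the base vertex as $0\in Q$. Divide each edge $\eta$ into thirds, and regard the two new vertices as $\eta$ and $\eta+d$. The middle third keeps the old label. Each outer third receives a new label of its own, which stands for $1\in P\times P$. We call all of these labels {\it letters}.

For a letter $\xi$, let $U_\xi\subset Q$ be the set of endpoints of edges labeled $\xi$. All of these edges have the same difference $d_\xi$ between their terminal and initial points. The vectors $d_\xi$ span $Q$. For $e\in\Z$, a {\it move} $\xi^e$ is a passage from a state $q\in U_\xi$ to a state $q+ed_\xi\in U_\xi$. A {\it run} is a sequence of moves from $0$ to $q_\omega$. Let $\omega_j$ be the word formed by those of its moves that use $\alpha_j$ or $\beta_j$. The run is {\it accepting} if $\omega_1$ and $\omega_2$ are trivial in the free groups on these letters.

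\begin{lemma}\label{runs}
If there is an accepting run, then $\omega=1$ in $G$. If $\omega=1$, then there is an accepting run in which every exponent is even.
\end{lemma}
\begin{proof}
According as $e\equiv0,1,-1\pmod 3$, a move $\xi^e$ stays still, follows an edge labeled $\xi$, or follows one backwards. This proves the first statement.

If $\omega=1$, there is a run with $\omega_1$ and $\omega_2$ trivial in $P$. Add multiples of $3$ to make all exponents even. In a nonempty word that is trivial in $P$, some maximal block of powers of one letter has exponent sum divisible by $3$, and so here by $6$. Change one exponent by a multiple of $6$ to make the sum zero. Then ignore this block and induct.
\end{proof}

\section{Bands}\label{bands}
In this section we give a criterion for $\Psi$ to be injective, and we prove the two lemmas that will let us check it.

\subsection{Collisions}
Fix a system with two distinguished particles $A^+$ and $A^-$. Let $C\to X$ be the regular cover corresponding to $F_Y$. An edge of $C$ is a possible position of all the particles, and each particle defines a map $C\to Y$. We make the following assumption.

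\begin{itemize}
\item[(H)] All black vertices of $Y$, and hence of $C$, have valence $2n$. There is a set $Z$ of black vertices of $C$, called {\it collisions}, one of which lies on the base edge. At each collision, $A^+$ and $A^-$ arrive along opposite edges at the same unmarked vertex, and every other particle arrives alone at an unmarked vertex.
\end{itemize}

A {\it band} is a homotopy class of paths from $A^-$ to $A^+$ in the complement in $Y^\circ$ of the other particles. The points $A^\pm$ themselves are not removed. A motion of the particles carries bands to bands. On an edge of $C$ at a collision there is a {\it short band}, which runs straight through the vertex where $A^\pm$ meet.

A {\it trip} is a nonempty sequence of steps that starts and ends on edges of $C$ at collisions, subject to two conditions. The colors of the steps alternate, beginning and ending with white, and no step at a collision has turn divisible by $2n$. A trip is {\it returning} if it carries the short band to the short band.

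\begin{proposition}\label{criterion}
If there is no returning trip, then $\Psi$ is injective.
\end{proposition}
\begin{proof}
Delete from $C$ all points over $0,1,\infty$ except the collisions. Let $U$ be the universal cover of the result, and let $\widetilde Z\subset U$ be the preimage of $Z$. Any two distinct points of $\widetilde Z$ are joined by the lift of a trip: take a connecting path with as few steps as possible.

By (H), the particles define maps $U\to Y^\circ$ that never coincide, except that $A^+=A^-$ on $\widetilde Z$. Since $U$ is contractible, we may identify the complements of the other particles with one fixed surface $Y^*$. Then $A^\pm$ become maps $a_\pm:U\to Y^*$. Choose lifts $\tilde a_\pm$ to the universal cover of $Y^*$. For $\zeta\in\widetilde Z$, define $h_\zeta\in\pi_1(Y^*)$ by $\tilde a_-(\zeta)=h_\zeta\tilde a_+(\zeta)$. A path from $\zeta$ to $\zeta'$ carries the short band to the short band if and only if $h_\zeta=h_{\zeta'}$. So by hypothesis the $h_\zeta$ are distinct.

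An element of $\ker\Psi$ carries the short band to itself. Its action on $U$ therefore fixes a point of $\widetilde Z$, and so it lies in $\pi_1(U\setminus\widetilde Z)$. This group is free on loops $\theta_\zeta$ about the points $\zeta\in\widetilde Z$. The restriction of $\Psi$ to it is induced by $(a_-,a_+)$. It takes values in the two-strand pure braid group of $Y^*$, which is a subgroup of the braid group of all the particles. More precisely, it takes values in the kernel $K$ of the map to $\pi_1(Y^*)\times\pi_1(Y^*)$. The group $K$ is free, as it lies in the fundamental group of $Y^*$ minus a point.

The winding numbers of the first lifted strand about the translates of the second give a homomorphism $K\to\Z[\pi_1(Y^*)]$. It sends $\Psi(\theta_\zeta)$ to $\pm h_\zeta$. Thus any $k$ of the elements $\Psi(\theta_\zeta)$ generate a free group of rank exactly $k$. Since finitely generated free groups are Hopfian, they generate it freely. Hence $\Psi$ is injective.
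\end{proof}

A returning trip is still returning if we discard some particles other than $A^\pm$, or erase some marks. The same is true if we then divide $Y$ by a group of automorphisms over $X$ that preserves the remaining marks and the remaining particles other than $A^\pm$. The lemmas below apply to these smaller systems too.

\subsection{Fingers}
Each edge of $Y$ is crossed by a dual arc that joins face centers. Thicken these arcs to disjoint {\it strips}, so that each particle lies inside the strip of its edge. The rest of $Y^\circ$ consists of one {\it cell} for each vertex. Each strip has a black side and a white side, named after the adjacent cells.

The sides cut a path into {\it pieces}. A band is {\it taut} if no piece with both ends on one side can be homotoped into that side. By the normal form theorem for graphs of groups, each band has a taut representative, unique up to homotopy of its pieces. A {\it finger} is a piece of the taut band that lies in a strip and has both ends on the same side. It must wind around a particle other than $A^\pm$.

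The {\it star} of a vertex is the union of its cell and the adjacent strips. The black stars tile $Y^\circ$. A black step is realized by a homeomorphism supported in their interiors. So it acts separately on each maximal subpath of the band in a black star, and it creates no cancellation across white sides. The same holds with the colors exchanged.

A particle other than $A^\pm$ {\it slips} during a step if all three of the following hold: the vertex that it visits is unmarked, the turn is divisible by the valence of that vertex, and no other particle except perhaps $A^\pm$ visits that vertex in the same step.

\begin{lemma}\label{fingers}
If no particle slips during a returning trip, then the band never has a finger during that trip.
\end{lemma}
\begin{proof}
We claim that a finger on the white side of a particle's strip, just before a black step, gives rise to a finger on the black side of its strip just after that step.

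The finger is a maximal subpath in a black star. After the step it has the form $\gamma c^r\gamma^{-1}$, where $r\ne0$, $c$ is a small loop about the particle, and $\gamma$ runs from the white side of the old strip to the particle. Make $\gamma$ taut. If it crosses a black side at all, then its last crossing is into the new strip, and we have the desired finger. This is automatic if the new strip differs from the old one. Otherwise the turn is divisible by the valence, and the step acts on the star as a nonzero power of the Dehn twist about a curve parallel to its boundary. Since the particle does not slip, this curve surrounds at least two punctures. So $\gamma$ cannot be homotoped into the strip, and the claim follows.

The claim also holds with the colors exchanged, and the colors of the steps alternate. So a finger on the side facing away from the next step persists to the end of the trip. A finger on the other side persists to the beginning, by the same argument for the reversed trip. But the short band has no fingers.
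\end{proof}

The {\it trail} is the taut form of the band after all particles other than $A^\pm$ are discarded. During a trip, it is found by extending the initial short band along the tracks of $A^-$ and $A^+$ and tightening. If the band has no fingers, then it runs through the same sequence of strips and cells as the trail.

A {\it passage} at a vertex $v$ is a subpath of the band that crosses a strip $i$, then the cell of $v$, and then a strip $i'\ne i$. A particle in another strip at $v$ is {\it on the right} of the passage if its edge lies counterclockwise between $i$ and $i'$, and {\it on the left} otherwise. A particle in strip $i$ or $i'$ is on the right, or on the left, if the passage crosses that strip by a straight arc leaving the particle on that side.

\begin{lemma}\label{sides}
Consider a step of the color of $v$, with turn $k$, such that the band has no finger before or after it. Let $\nu$ be the valence of $v$. In the following, the particles are different from $A^\pm$.
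\begin{enumerate}
\item A particle on the right of a passage at $v$ remains on the right. The same holds for the left.
\item If $\nu$ divides $k$, then there cannot be particles on both sides of a passage at $v$.
\item Suppose that the band ends at $A^+$ in a strip $i$ at $v$, which it enters from the side away from $v$. Suppose that strip $i+l$ contains a particle, where $0<l<\nu$. Then either $0<l+k<\nu$ or $\nu$ divides $l+k$. If $k=1$ and $l=\nu-1$, then the particle ends in strip $i$, on the left of the band.
\end{enumerate}
\end{lemma}
\begin{proof}
Since there are no fingers, a passage is still a passage after the step. Discard all punctures in the star except for the particles in question.

For (1), the side of the particle determines the homotopy class of the passage in the once-punctured star. The step preserves this class, and conversely the class determines the side.

For (2), the two particles return to their strips, on the same sides as before. So the class of the passage in the twice-punctured star is unchanged. But the passage separates the two punctures, and the step is a nonzero power of the Dehn twist about a curve around both. This changes the class, a contradiction.

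For (3), use a frame that rotates with the particles. Then $A^+$ and the particle rest at positions $0$ and $l$. The point where the band last enters the star moves along the boundary from $0$ to $-k$. The band winds once around the particle each time this point passes a position congruent to $l$ modulo $\nu$. If $\nu$ does not divide $l+k$, then this last part of the band avoids the new strip of the particle, since there are no fingers. Hence $l-\nu<-k<l$. The final assertion is immediate from the same description.
\end{proof}

\section{Constructing the Cover}\label{construction}
In this section we build a system out of the automaton of Section \ref{automaton}. Put $\widehat Q=Q\times\Z/2$, and identify $Q$ with $Q\times0$.

\subsection{A finite tree}
Choose a multiple $n\geq16$ of $4$ such that $n/4$ exceeds the number of letters. Let $T$ be the planar bipartite tree of valence $n$. The group $\Gamma\cong\Z/n*\Z/n$ of automorphisms preserving colors and cyclic orders acts simply transitively on the edges of $T$. Let $\rho_v\in\Gamma$ be the rotation by one notch about the vertex $v$.

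Choose a finite subtree $D\subset T$ of the following shape, with one branch from the hub for each letter $\xi$:
\[
\xymatrix@C=11pt@R=14pt{
s\ar@{-}[r]&\text{fence 1}\ar@{-}[r]&g_*\ar@{-}[r]&\text{entrance}\ar@{-}[r]&\bullet\ar@{-}[r]\ar@{-}[d]&\text{exit}\ar@{-}[r]&t\\
\xi\ar@{-}[r]&\xi\text{-corridor}\ar@{-}[r]&\text{hub}\ar@{-}[r]&\text{fence 2}\ar@{-}[r]&\text{test}
}
\]
The leaf $s$ is black, and the leaves $t$ and $\xi$ are white. The two {\it fences} and the {\it corridors} (entrance, exit, test, and one for each $\xi$) are long disjoint paths of vertices that have valence two in $D$. The vertex $g_*$ also has valence two in $D$. At every such vertex the two edges of $D$ are opposite. At the two branching vertices, any two edges of $D$ are at least four notches apart.

A {\it gate} is a triple $(g_j,f_j,q_j)$, where $g_j$ is a vertex of a corridor, $f_j$ is a vertex of the same color in a fence, and $q_j\in\widehat Q$. We choose the following gates.
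\begin{itemize}
\item In the entrance, one gate for each $q_j\neq0$, with $f_j$ in fence 1.
\item In the exit, one gate for each $q_j\neq q_\omega$, with $f_j$ in fence 1.
\item In the $\xi$-corridor, one gate for each $q_j\notin U_\xi$, with $f_j$ in fence 1.
\item In the test corridor, one gate for each $q_j\in\widehat Q$, with $f_j$ in fence 2.
\end{itemize}
We also choose a vertex $f_*$ in fence 1 with the color of $g_*$. All of these vertices are taken to be distinct.

For each gate, choose $m_j\in\Gamma$ with $m_jg_j=f_j$ such that $m_jD$ crosses $D$ at right angles. Choose $m_*$ in the same way for $g_*$ and $f_*$. These translates of $D$ are pairwise disjoint, and each meets $D$ in one vertex. Let $D^+$ be the union of $D$ and these translates. Any two edges of $D^+$ at a common vertex are at least four notches apart.

\subsection{Watchers}
Number the edges at $s$ modulo $n$. The {\it parity} $\epsilon\in\{0,1\}$ of a vertex $v\ne s$, or of an end of $T$, is the parity of the first edge of the geodesic to it from $s$. Write $|v|$ for the distance from $s$. A {\it face line} is a line in $T$ that turns by $1$ at every vertex, in one of its two directions. Fix $L_0$ greater than the diameter of $D$, and put $L_1=5L_0$.

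Let $\W\subset\Gamma$ be the finite set consisting of the following elements, for $\epsilon=0,1$.
\begin{enumerate}
\item[(a)] The rotations $\rho_v^{2+\epsilon}$, where $v\notin D$ has parity $\epsilon$ and $|v|\le4L_\epsilon$.
\item[(b)] The rotations $\rho_v^{\pm1}$, where $v$ has parity $\epsilon$ and $L_\epsilon\le|v|\le4L_\epsilon$.
\item[(c)] The translations along face lines $\ell$ whose repelling end has parity $\epsilon$, of the following lengths. If the distance from $s$ to $\ell$ is less than $L_\epsilon$, the length is $2L_\epsilon$. If the distance lies in $[L_\epsilon,3L_\epsilon]$, the length is $2$.
\end{enumerate}
We call the elements of $\W^+=\W\cup\rho_s^3\W$ {\it watchers}.

\begin{lemma}\label{watchers}
For each watcher $m$, the tree $mD$ is disjoint from $D^+$. The vertices $ms$, for $m\in\W^+$, are distinct.
\end{lemma}
\begin{proof}
Let $m\in\W$. At its middle vertex $c$, the geodesic $[s,ms]$ turns by $2+\epsilon$ in case (a), and by $\pm1$ in cases (b) and (c). In the latter two cases its length lies in $[2L_\epsilon,8L_\epsilon]$. The vertex $c$ is not in $mD$. In case (a) this is because $m$ fixes $c\notin D$, and in the other cases it is because $c$ is too far from $ms$. So every geodesic from $s$ to $mD$ makes a turn of at most three notches. The same is then true for $\rho_s^3mD$. No geodesic in $D^+$ makes such a turn, which proves the first statement.

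The sequence of turns along $[s,ms]$ determines $\epsilon$, through its middle term or its length. The first edge of $[s,ms]$ has parity $\epsilon$, unless $m$ is a translation along a line through $s$, in which case it has parity $1-\epsilon$. This exceptional case occurs exactly when the turns are all $1$ or all $-1$. So the sequence of turns determines the parity of the first edge. Since $\rho_s^3$ preserves the former and changes the latter, the sets $\W s$ and $\rho_s^3\W s$ are disjoint.

It remains to see that $ms$ determines $m\in\W$. This is clear in the exceptional case. In all other cases $m$ takes the first edge of $[s,ms]$ to the last, and this determines $m$.
\end{proof}

\subsection{The system}\label{system}
Take an abstract copy $D'$ of $D$, and write $v'$ for the copy of $v$. Glue $D'$ to $D\cup m_*D$ by identifying $g_j'$ with $f_j$ for each gate, using $m_j$ to match up the $n$ slots for edges. We complete the result to a cover in the manner of Stallings \cite{Stallings}. Add vertices until there are as many black as white, pair the empty black slots with the empty white slots, and keep the component containing $D$. This gives a cover $\Sigma'\to X$ with all valences equal to $n$. There is a covering of graphs $\pi':T\to\Sigma'$ that restricts to the inclusion on $D\cup m_*D$. The map $\pi'm_j$ takes $D$ to $D'$ in the obvious way, and so it does not depend on the gate $j$.

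The group $\Gamma$ is residually finite. So we can find a finite-index normal subgroup $N$, contained in the deck group of $\pi'$, such that a large ball about $s$ embeds in $N\backslash T$. We take this ball to have radius greater than $4L_1$ and to contain $D^+$ and $mD$ for every watcher $m$. Let $\Sigma\to X$ be the corresponding regular cover. It factors through $\Sigma'$, and $\Gamma$ acts on it. It has positive genus, by Euler's formula. We regard the ball as a subset of $\Sigma$.

We now define an abelian cover $Y\to\Sigma$, branched over vertices and face centers. Its group is
\[
H=\mathbb F_2^{\{0,*\}\cup\W^+}\times\widehat Q,
\]
with coordinates $\chi_0$, $\chi_*$, $\chi_m$ and $\kappa$. The local monodromy $\mu_v\in H$ at the vertices can be prescribed freely, since we impose no condition at the face centers. We require that:
\begin{itemize}
\item $\chi_0(\mu_v)=1$ for every vertex $v$;
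\item $\chi_m(\mu_v)=1$ exactly for $v\in\{s,ms\}$, for each watcher $m$;
\item $\chi_*(\mu_v)=1$ exactly for $v\in\{s,m_*s,m_*t\}$;
\item the cover defined by $\kappa$ is pulled back from a $\widehat Q$-cover $Y'\to\Sigma'$, whose local monodromy is $d_\xi$ at each leaf $\xi'$, is $(0,1)$ at $s'$, and is zero at all other vertices.
\end{itemize}
The $\mu_v$ generate $H$, so $Y$ is connected. At a vertex of $Y$ over $v$, the element $\mu_v$ acts as the rotation by $n$ notches. Black vertices of $Y$ have valence $2n$, and white vertices have valence $2n$ or $6n$. Put $\sigma=\mu_s$.

\p{Marked vertices} Let $Y_*\to\Sigma$ be the double cover defined by $\chi_*$. The preimage of $D$ in $Y_*$ consists of two copies $D_1,D_2$ of $D$, joined at the point over $s$. We mark the vertices of $Y$ that lie over the leaves $\alpha_1,\beta_1$ of $D_1$ or over the leaves $\alpha_2,\beta_2$ of $D_2$. We also mark all vertices of $Y$ over the vertices of $D$ that are not leaves.

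\p{Particles} Let $z_0$ be the edge of $D$ at $s$. The particles are as follows.
\begin{itemize}
\item $A^+$ is an edge over $z_0$, and $A^-=\sigma A^+$.
\item For each watcher $m$, the particles of {\it type} $m$ form one orbit of $\ker\chi_m$ over $mz_0$.
\item The particles of type $m_*$ form one orbit of $\ker\chi_*$ over $m_*z_0$.
\item For each gate, the particles of type $m_j$ form one orbit of $\ker\kappa$ over $m_jz_0$, chosen as below.
\end{itemize}
As the particles move, we write $z$ for the edge of $\Sigma$ under $A^\pm$. The particles of type $m$ then lie over $mz$. We say that a step is {\it at} $v$ if $z$ visits the vertex $v$.

All gate particles lie over a single edge of $\Sigma'$. Fix an edge $y$ of $Y'$ over it, and let $y$ move along with them. The cover $Y'$ is trivial over $D$, and also over $D'$ with its leaves removed. Label the sheets of each by $\widehat Q$. When $z\in D$, define the {\it state} to be the sheet of $y$ minus the sheet of the image of $A^\pm$. Choose $y$ so that the initial state is $0$. While $z$ stays in $D$, the state changes only during steps at $s$ and at the leaves $\xi$. A step at $\xi$ with turn $en$ adds $ed_\xi$.

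The particles of type $m_j$ are the edges over $m_jz$ that map to $y+c_j$. We choose the constant $c_j\in\widehat Q$ so that the following holds.
\begin{itemize}
\item[(G)] When the particles of type $m_j$ pass over $f_j$, they do so in the sheet of $Y'$ over $D$ that contains the image of $A^\pm$ if and only if the state is $q_j$.
\end{itemize}

\p{Collisions} Let $Z$ be the set of vertices of $C$ at which $z$ visits $s$. Then (H) holds. Indeed, the vertices $s$, $ms$, $m_*s$ and $m_js$ are distinct by Lemma \ref{watchers}, and nothing over them is marked. At each of them other than $s$, the local monodromy has order two and does not preserve the orbit of particles that arrives there.

Let $p:\widetilde X\to X$ be the cover that Proposition \ref{dictionary} associates to this system. Every step of its construction is effective.

\begin{lemma}\label{wcl}
The cover $p$ has the weak curve lifting property.
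\end{lemma}
\begin{proof}
An essential simple closed curve in $X$ bounds a disk containing $x_0$ and exactly one of $0,1,\infty$. The preimage of this disk in $Y$ is a union of disks. We claim that one of them contains two points of $E$.

If the third point is $\infty$, any disk containing a particle will do. Otherwise, move $x_0$ to that point within the disk, so that $z$ arrives at a vertex $v$ of $\Sigma$. If $v=s$, then $A^+$ and $A^-$ meet. If $v\neq s$, choose a watcher $m$ with $mv\neq s$. Then $\chi_m(\mu_{mv})=0$, and so particles of type $m$ meet. This proves the claim.

The preimage in $\widetilde X$ of such a disk is connected and has negative Euler characteristic. Each component of its complement has positive genus. So its boundary curves are essential.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}
We show that a returning trip must stay in $D$, and then that it must describe an accepting run. Afterwards we turn an accepting run into an element of $\ker\Psi$.

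Every trip starts with $z$ on an edge at $s$. We lift the path of $z$ to $T$, starting at $s$, and we keep the name $z$ for the lift.

\subsection{Confinement}
\begin{proposition}\label{confine}
During a returning trip, $z$ stays in $D$.
\end{proposition}
\begin{proof}
Discard all particles other than $A^\pm$ and the watchers, erase all marks, and divide $Y$ by $\widehat Q$. In the resulting system every vertex has valence $2n$. We begin with two observations.

First, in a step whose turn is divisible by $2n$, each watcher particle shares its vertex with another one that is at least three notches away. To see this, suppose that a particle of type $m$ visits a vertex over $v$. The step is not at a collision, so $v\neq ms$. If $v\ne s$, then $\chi_m(\mu_v)=0$, and the opposite edge also carries a particle of type $m$. If $v=s$, we use the watcher $m'=\rho_s^{\pm3}m$. Since $\chi_{m'}(\sigma)=1$, one particle of type $m'$ visits each vertex over $s$, and it is $\pm3$ or $n\pm3$ notches away. In particular no particle slips. By Lemma \ref{fingers} there are never any fingers, and Lemma \ref{sides} applies to every step.

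Second, the trail consists of two halves that are exchanged by $\sigma$. Given any edge over $mz$, either it or its image under $\sigma$ carries a particle of type $m$. So whenever we want a particle of type $m$ on a particular edge over $mz$ next to the half ending at $A^+$, we may assume that it is there, after exchanging the names of $A^+$ and $A^-$.

Now suppose that $z$ leaves $D$. The trip is returning, so the path of $z$ in $T$ is closed. After it first leaves $D$, it therefore moves outward along a geodesic $s=v_0,v_1,\dots,v_r$, until it makes a turn divisible by $n$ at $v_r\notin D$. The trail grows without cancellation during this time. For $v_i\notin D$, let $k_i$ be the turn of the step at $v_i$. Let $\epsilon$ be the parity of $v_r$, and put $L=L_\epsilon$.

\medskip
{\it Step 1: $r>4L$.} Otherwise $\rho_{v_r}^{2+\epsilon}$ is a watcher. Before the step at $v_r$ it has particles $l=2+\epsilon$ and $l=2+\epsilon+n$ notches from $A^+$. Since $k_r$ is a nonzero multiple of $n$, one of these violates Lemma \ref{sides}(3).

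\medskip
{\it Step 2: $k_i=\pm1$ for $L\le i\le4L$.} Apply Lemma \ref{sides}(3) to the watchers $\rho_{v_i}^{\pm1}$, with $l=1$ and $l=2n-1$. The first gives $0\le k_i\le 2n-2$ or $k_i\equiv-1\pmod{2n}$. The second gives $2-2n\le k_i\le0$ or $k_i\equiv1\pmod{2n}$. Since $k_i\neq0$, we get $k_i=\pm1$.

\medskip
{\it Step 3: there is no $i$ with $L<i<4L$ and $k_{i-1}=k_{i+1}=-k_i$.} Suppose there is. We treat $k_i=1$, as the other case is its mirror image. By Lemma \ref{sides}(3), the step at $v_i$ puts a particle of type $\rho_{v_i}^{-1}$ in the strip of the trail between $v_{i-1}$ and $v_i$, on the left. In the next step this particle visits the vertex of the trail over $v_{i-1}$ and turns by $-1$. The trail turns by $-1$ there, so all edges off the trail are on the right. The particle moves to one of them, contradicting Lemma \ref{sides}(1).

\medskip
{\it Step 4: a watcher follows the trail along a face.} We find a sign $\delta$, an even number $\lambda$ and a vertex $u$ of the trail such that:
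\begin{itemize}
\item the trail does not turn by $\delta$ at $u$, modulo $2n$;
\item it turns by $\delta$ at the next $\lambda$ vertices, the last of which lies over some $v_i\notin D$;
\item the backward translation $m$ of length $\lambda$ along the corresponding face line of $T$ is a watcher.
\end{itemize}

Suppose first that $k_i\ne k_{i+1}$ for some $i$ with $L\le i<3L$. Then $k_{i+1}=k_{i+2}$ by Step 3. Take $\delta=k_{i+1}$ and $\lambda=2$, and let $u$ lie over $v_i$. The face line is at distance $i$ from $s$, so $m$ is a watcher by (c).

Otherwise $k_L=\dots=k_{3L}$. Let $\delta$ be this common value, let $\lambda=2L$, and let $u$ be the last vertex of the trail before $v_L$ at which it does not turn by $\delta$. The trail turns by $n$ at its center, and it never turns by $\pm1$ between two edges over $D$. So $u$ is at most $L+1$ edges before $v_L$, and the vertex $\lambda$ edges after $u$ lies over some $v_i$ with $2L-1\le i<3L$. The face line is at distance less than $L$ from $s$, so again $m$ is a watcher by (c).

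\medskip
{\it Step 5: the contradiction.} We treat $\delta=1$, as the other case is its mirror image. The face then lies on the right of the trail. When $A^+$ passes the vertex $\lambda$ edges after $u$, a particle of type $m$ passes $u$ along the boundary of this face. It enters along an edge that is off the trail and on the right, and it leaves along the trail. By Lemma \ref{sides}(1), it follows the trail on the right for as long as the turns $k_i$ are congruent to $1$ modulo $2n$.

Consider the first later turn $k$ that is not congruent to $1$. There is one, because $n$ divides $k_r$. In this step the particle visits a vertex where the trail turns by $1$, so all edges off the trail are on the left. If $2n$ does not divide $k$, the particle moves to such an edge, contradicting Lemma \ref{sides}(1). If $2n$ divides $k$, then by our first observation such an edge carries another particle. This contradicts Lemma \ref{sides}(2).
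\end{proof}

\subsection{From trips to runs}
We now work in $Y$ again, with its marks. Suppose that $z$ stays in $D$. We say that the trail {\it crosses} a fence vertex $f$ at a vertex $u$ over $f$ if it has a passage at $u$ whose two edges lie over different edges of $D$.

\begin{lemma}\label{cross}
Let $(g,f,m)$ be $(g_j,f_j,m_j)$ or $(g_*,f_*,m_*)$. Suppose that in some step $z$ passes through $g$ from one edge of $D$ to the other, that the trail crosses $f$ at $u$, and that a particle of type $m$ visits $u$. Then the band has a finger before or after this step.
\end{lemma}
\begin{proof}
The vertex $u$ has valence $2n$, and $\mu_f$ preserves the particles of type $m$. Four edges at $u$ lie over $mD$. The particles occupy two opposite ones before the step and the other two after it. An odd number of these four edges are on the right of the passage. So the number of particles on the right changes, which Lemma \ref{sides}(1) forbids in the absence of fingers.
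\end{proof}

\begin{proposition}\label{sound}
If there is a returning trip, then there is an accepting run.
\end{proposition}
\begin{proof}
By Proposition \ref{confine}, $z$ stays in $D$.

We first show that the trip has a step at $t$. Suppose that $z$ never passes through $g_*$. Then every step is either at a marked vertex, or at a collision with turn not divisible by $2n$. So the trail never shortens, and the trip is not returning. Hence $z$ does pass through $g_*$.

When this first happens, the trail is invariant under $\sigma$, and both of its halves cross $f_*$. Since $\chi_*(\sigma)=1$, particles of type $m_*$ visit one of the two crossings. Discard all particles except these and $A^\pm$. By Lemma \ref{cross} there is a finger, so by Lemma \ref{fingers} some particle of type $m_*$ slips during the trip. Over the vertices of $m_*D$ other than $m_*s$ and $m_*t$, these particles arrive in pairs. No slip occurs at a collision. So there is a step at $t$.

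Now keep only $A^\pm$ and the gate particles. Over each vertex $v\neq m_js$ of $m_jD$, the element of order two in $\langle\mu_v\rangle$ lies in $\ker\kappa$, so the gate particles arrive in pairs. Hence they never slip, and there are never any fingers. The trail lies over a single sheet of $Y'$. By (G) and Lemma \ref{cross}, $z$ never passes through $g_j$ in state $q_j$ while the trail crosses $f_j$.

Say that $z$ {\it traverses} a corridor if it moves from one end to the other without leaving it. During a traversal the state is constant, and the trail crosses every vertex of fence 1. By the choice of the gates, we conclude the following.
\begin{itemize}
\item The entrance is traversed only in state $0$, and the exit only in state $q_\omega$.
\item The $\xi$-corridor is traversed only in states belonging to $U_\xi$.
\item When the test corridor is traversed, the trail does not reach the hub. Otherwise it would cross every vertex of fence 2 throughout the traversal.
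\end{itemize}

Consider the part of the trip that ends with the first step at $t$ and begins with the last traversal of the entrance before that step. Between an outward traversal of the $\xi$-corridor and the next inward one, the steps at $\xi$ have some total turn $en$, and the state changes by $ed_\xi$. This is a move $\xi^e$. These moves form a run. Let $\omega_1,\omega_2$ be its two words.

During this part of the trip, one of $A^\pm$ stays over $D_1$ and the other over $D_2$; say $A^+$ is over $D_1$. Project the trail to a neighborhood of $D_1\cup D_2$ in $Y_*$, punctured at the leaves $\alpha_1,\beta_1$ of $D_1$ and $\alpha_2,\beta_2$ of $D_2$. Every vertex of $Y$ over these punctures is marked. So the trail determines an element of the free group on $\alpha_1,\beta_1,\alpha_2,\beta_2$. This element is trivial whenever the test corridor is traversed. All of the moves occur between the first and the last of these traversals, and they change the element from $1$ to $\omega_2^{-1}\omega_1$. Hence $\omega_1$ and $\omega_2$ are both trivial, and the run is accepting.
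\end{proof}

\subsection{From runs to the kernel}
\begin{proposition}\label{complete}
If there is an accepting run with even exponents, then $\Psi$ is not injective.
\end{proposition}
\begin{proof}
Let $z_1$ be the edge of $D$ just beyond the test corridor. For each letter $\xi$, fix a sequence of steps that takes $z$ directly from $z_1$ to the edge at the leaf $\xi$. Define $\gamma\in F$ as follows. Starting from the initial position, move $z$ directly from $z_0$ to $z_1$. For each move $\xi^e$ of the run, follow the fixed steps to $\xi$, turn by $en$, and retrace the fixed steps. Finally, move $z$ directly from $z_1$ to the edge at $t$.

Let $a$ be the short band in the initial position, now regarded as an embedded arc up to isotopy. We follow $a$ as it is carried along by $\gamma$. Thicken $D$ and its translates $mD$, $m_*D$, $m_jD$ in $\Sigma$, so that $D\cup m_*D$ meets the others only near the vertices $f_j$. Each particle stays over the thickening of its own tree. We claim that no watcher or gate particle needs to touch the arc. It then follows that the arc stays over the thickening of $D\cup m_*D$.

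For the watchers, the claim follows from Lemma \ref{watchers}. Consider a gate with $f_j$ in fence 1. Since we are following a run, $z$ never passes $g_j$ in state $q_j$. So by (G) the particles of type $m_j$ pass over $f_j$ in a sheet that does not contain the arc.

It remains to consider the gates of the test corridor. When $z$ first goes through this corridor, the arc has not reached fence 2. While the moves are made, $A^+$ and $A^-$ travel in the regions that lie over the parts of $D_1$ and $D_2$ beyond $z_1$. These two regions are disjoint, and no other particle enters them during this time. Since the exponents are even, each move takes each of $A^\pm$ along a closed loop, which circles one vertex over $\xi$ some number of times. In the region over $D_j$, this vertex is marked only when $\xi$ is $\alpha_j$ or $\beta_j$. Since $\omega_j$ is trivial in the free group, the whole loop is nullhomotopic in that region minus its marked vertices. So after the moves the arc can be isotoped back off fence 2, before $z$ returns through the test corridor. This proves the claim.

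After $\gamma$, perform the step $\tau_1^{6n}$, which lies in $F_Y$. It is supported in small disks about the vertices that the particles visit. The vertices of $Y$ over $t$ and $m_*t$ are unmarked. Each is visited by at most one particle, because $\mu_t\neq\sigma$ and $\chi_*(\mu_{m_*t})=1$. So these disks contribute nothing. All of the other disks miss the arc. Therefore $\Psi(\gamma\tau_1^{6n}\gamma^{-1})$ preserves $a$ up to isotopy.

By (H), the braid $\Psi(\tau_0^{2n})$ is the full twist about $a$. Hence
\[
[\tau_0^{2n},\,\gamma\tau_1^{6n}\gamma^{-1}]\in\ker\Psi .
\]
This commutator is nontrivial in the free group $F$.
\end{proof}

\p{Finishing the proof} We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{main}]
Let $p$ be the cover constructed in Section \ref{system}. Part (1) holds by Proposition \ref{dictionary}, and part (2) is Lemma \ref{wcl}.

If $\omega=1$ in $G$, then $\Psi$ is not injective, by Lemma \ref{runs} and Proposition \ref{complete}. If $\omega\neq1$, then there is no returning trip, by Lemma \ref{runs} and Proposition \ref{sound}. In that case $\Psi$ is injective by Proposition \ref{criterion}. Part (3) now follows from Proposition \ref{dictionary}.
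\end{proof}

\end{document}
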